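\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref,cleveref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\vr}{\varepsilon}
\newcommand{\fbp}{{\mathrm{FBL}}^{(p)}}
\newcommand{\ran}{\mathrm{ran}\,}

\title[Multiplication plus compact]{Banach lattices on which every operator is a multiplication plus a compact operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a reflexive Banach lattice of functions on $[0,1]$, with the $1$-Positive Approximation Property, on which every bounded operator is a compact perturbation of a multiplication operator. No disjoint sequence in this lattice spans a complemented subspace, which solves the complemented disjoint sequence problem. In fact, no infinite dimensional complemented subspace has an unconditional basis. Carried out over $\Nat$, the same construction gives a reflexive space with an unconditional basis on which every operator is diagonal plus compact. On both lattices, the regular operators are norm dense among all operators. We also show that the free lattice $\fbp[E]$ has a Schauder basis whenever $E$ is separable and has the Bounded Approximation Property.
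\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and preliminaries}\label{intro}

A Banach lattice has the \emph{$\lambda$-Positive Approximation Property} (\emph{$\lambda$-PAP}) if its identity is a point-norm limit of positive finite rank operators of norm at most $\lambda$. Dropping positivity, we obtain the \emph{$\lambda$-Approximation Property} (\emph{$\lambda$-AP}). Oikhberg \cite{Oi} proved that the free $p$-convex lattice $\fbp[E]$ has the $\lambda$-PAP whenever $E$ has the $\lambda$-AP. His approximants come from positive projections, attached to finite partitions of unity. In classical function spaces, conditional expectations play this role. There one can also average over infinite partitions, and so project onto spans of disjoint sequences. It is natural to ask how much of this supply of operators is forced by the lattice structure, or by positive approximation.

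Every Banach function lattice carries compact operators, as well as the operators $M_g : f \mapsto gf$, with $g$ bounded. Our main result shows that there need be nothing else.

\begin{thm}\label{main}
Let $(\Omega,\mu)$ be either $[0,1]$ with Lebesgue measure, or $\Nat$ with $\mu(\{k\}) = 2^{-k}$. There exists a Banach lattice $X$ of measurable functions, $L_\infty(\mu) \subset X \subset L_1(\mu)$, with the following properties.
\begin{enumerate}
 \item $X$ is separable and reflexive.
 \item $X$ has the $1$-PAP. If $\Omega = [0,1]$, the Haar system is a Schauder basis of $X$. If $\Omega = \Nat$, the unit vectors form a $1$-unconditional basis.
 \item Every bounded operator $T$ on $X$ can be written as $T = M_g + R$, where $g \in L_\infty(\mu)$, $\|g\|_\infty \leq \|T\|$, and $R$ is compact.
\end{enumerate}
\end{thm}

We know of no earlier infinite dimensional Banach lattice, atomic or not, with property (3). Here are three consequences, proved in \Cref{consequences}.

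First, it has been an open problem whether every infinite dimensional separable Banach lattice contains a disjoint sequence with complemented span; see \cite{FHSTT} and the survey \cite{FHT}. The answer is positive for non-reflexive lattices, for atomic ones, and for rearrangement invariant spaces. A further positive case appears in the recent preprint \cite[Section 4]{Ma}, where the general question is recorded as well. For $\Omega = [0,1]$, our lattice is a counterexample. Indeed, none of its infinite dimensional complemented subspaces has an unconditional basis.

Second, for $\Omega = \Nat$ we obtain a space with an unconditional basis on which every operator is diagonal plus compact. Thus its Calkin algebra is $\ell_\infty/c_0$.

Third, every operator on $X$ is a norm limit of regular operators (differences of positive ones). This fails on every infinite dimensional $L_p$-space with $1<p<\infty$ \cite{AV}.

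The closest earlier results are the following. Gowers \cite{G} constructed a space with an unconditional basis on which every operator is diagonal plus \emph{strictly singular}; see \cite{GM2}. Passing from strictly singular to compact is a separate difficulty: for instance, the hereditarily indecomposable space of \cite{GM1} does carry strictly singular non-compact operators \cite{AS}. Argyros and Haydon \cite{AH} overcame this difficulty in a $\mathcal{L}_\infty$-space, which is neither reflexive nor isomorphic to a lattice. There are also non-separable $C(K)$-spaces on which every operator is a multiplication plus a \emph{weakly} compact operator \cite{Ko,Pl}.

We borrow several ideas. The norm is of mixed Tsirelson type \cite{AD}, and uses a coding in the manner of \cite{MR,GM1,G}. The growth condition which we impose on weights is a form of saturation under constraints \cite{OS,AM}. As in \cite{AH}, compactness is tested on rapidly increasing sequences. In \cite{AH} this reduction relies on the Bourgain--Delbaen structure. Here it comes from a lattice splitting result (\Cref{split}), which is the main new ingredient.

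In \Cref{s:lattice} we define $X$, and establish positive approximation. \Cref{s:split} is devoted to the splitting. In \Cref{s:exact} we produce ``exact'' vectors, and deduce reflexivity. The proof of \Cref{main} is completed in \Cref{s:operators}. The only non-elementary result quoted in these sections is the standard reflexivity criterion for Banach lattices. Finally, \Cref{s:free} returns to free lattices, and turns the approximants of \cite{Oi} into a Schauder basis (\Cref{free basis}).

All spaces are real. For general background, see \cite{LT2} or \cite{MN}. We write $\ball(Z)$ for the closed unit ball of $Z$, and $B(Z)$ for the algebra of bounded operators on $Z$. The norm of $L_p = L_p(\mu)$ is $\| \cdot \|_p$, while $\| \cdot \|$ stands for the norm of $X$ or for the operator norm.

For $r \geq 0$, the finite algebra $\Sigma_r$ is generated by the dyadic intervals of length $2^{-r}$ if $\Omega = [0,1]$, and by $\{1\}, \ldots, \{r\}$ if $\Omega = \Nat$. In both cases its atoms have measure at least $2^{-r}$. We denote by $\EE_r$ the corresponding conditional expectation, and set $\alg = \cup_r \Sigma_r$.

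\section{The lattice, and positive approximation}\label{s:lattice}

\subsection{The norm}
Set
$$
m_1 = 8, \qquad n_j = m_j^4, \qquad b_j = 2^{n_j}, \qquad m_{j+1} = b_j^2, \qquad \eta_j = m_j^{-2} .
$$
Crude numerical inequalities which follow from this growth will be used without comment.

To each even $l \in \Nat$ assign a finite, possibly empty, sequence $\sigma(l)$ of members of $\Sigma_l$, in such a way that every finite sequence of members of $\alg$ is assigned to infinitely many $l$. This is possible since $\alg$ is countable. Let
$$
\DD_l = \big\{ \varphi \in L_\infty : 0 \leq \varphi \leq b_l, \ \|\varphi\|_1 \leq 1/m_l \big\} \qquad (l \in \Nat) .
$$

We shall enlarge $\DD_l$ to sets $\KK_l$ of bounded non-negative functions. Given such sets, a \emph{chain} of length $d$ consists of \emph{weights} $l_1 < \ldots < l_d$ and of functions $\varphi_i \in \KK_{l_i}$, satisfying
\begin{equation}\label{growth}
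\|\varphi_i\|_\infty \leq m_{l_{i+1}} \qquad (1 \leq i < d) .
\end{equation}
The chain is \emph{special} if its weights are even, and there exist $A_1, \ldots, A_{d-1} \in \alg$ so that
$$
\sigma(l_i) = (A_1, \ldots, A_{i-1}) \ \ (1 \leq i \leq d), \qquad \varphi_i = 0 \textrm{ outside } A_i \ \ (1 \leq i < d) .
$$
A chain is \emph{$l$-admissible} if $d \leq n_l$, $l_1 > l$, and, when $l$ is odd, the chain is special.

Let $(\KK_l)_{l \in \Nat}$ be the smallest family so that $\DD_l \subset \KK_l$, and $\varphi \in \KK_l$ whenever
\begin{equation}\label{rule}
0 \leq \varphi \leq \frac1{m_l} \sum_{i=1}^d \varphi_i \quad \textrm{for some $l$-admissible chain } (\varphi_i)_{i=1}^d .
\end{equation}
Every element of $\KK_l$ arises after finitely many applications of \eqref{rule}, so we can argue by induction on its construction. Note that $0 \leq \psi \leq \varphi \in \KK_l$ implies $\psi \in \KK_l$. For $f \in L_1$, define
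$$
s_l(f) = \sup_{\varphi \in \KK_l} \int |f| \varphi \, d\mu , \qquad \|f\| = \sup_l s_l(f) .
$$
By the definition of $\KK_l$,
\begin{equation}\label{recursion}
s_l(f) \leq \max \Big\{ b_l \|f\|_1 , \ \frac1{m_l} \sup \sum_i \int |f| \varphi_i \, d\mu \Big\} ,
\end{equation}
with the supremum running over $l$-admissible chains.

\begin{lem}\label{basic}
Let $l, t \in \Nat$, and suppose $f \in L_1$ satisfies $\|f\| < \infty$.
\begin{enumerate}
 \item If $\varphi \in \KK_l$, then $\|\varphi\|_1 \leq 2/m_l$, and $\|(\varphi - m_{t+1})_+\|_1 \leq 2^{t+2}/m_{t+1}$. In particular, $s_l(f) \leq 2 \|f\|_\infty / m_l$.
 \item If $\|f\| \leq 1$, then $\|f \one_{\{|f| > m_t\}}\|_1 \leq 1/b_t$.
 \item If $t' \geq t$, then every chain $(\varphi_i)_{i=1}^d$ satisfies
 $$
 \sum_{i=1}^d \int |f| \varphi_i \, d\mu \leq (t'-t+1) \|f\| + d \Big( m_t \|f\|_1 + \sup_{k > t'} s_k(f) \Big) .
 $$
\end{enumerate}
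\end{lem}

\begin{proof}
(1) The sets $\DD_k$ are convex, and the weights in a chain are distinct. By induction, every $\varphi \in \KK_l$ is therefore a finite sum $\sum_{k \geq l} 2^{k-l} \beta_k$, with $\beta_k \in \DD_k$. This gives the first inequality. The terms with $k \leq t$ add up to at most $2^{t+1} b_t \leq m_{t+1}$. The sum of the other terms has $L_1$-norm at most $2^{t+2}/m_{t+1}$.

(2) Suppose $S = \{|f| > m_t\}$ is not null, and let $c = \min\{ b_t , (m_t \mu(S))^{-1} \}$. Then $c \one_S \in \DD_t$, hence $c \int_S |f| \leq 1$. This rules out $c = (m_t \mu(S))^{-1}$. Thus $c = b_t$.

(3) By \eqref{growth}, all but the last of the functions with weight $l_i \leq t$ are bounded by $m_t$. That last function, and the at most $t'-t$ functions with $t < l_i \leq t'$, contribute at most $\|f\|$ each. The remaining ones have weights exceeding $t'$.
\end{proof}

Since the constant $1/8$ belongs to $\DD_1$, we have $\|f\|_1/8 \leq \|f\| \leq \|f\|_\infty$. The functions of finite norm form a Banach lattice, and we let $X$ be the closure of $L_\infty$ in it. By \Cref{basic}(1),
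\begin{equation}\label{vanish}
\lim_{l \to \infty} s_l(f) = 0 \qquad (f \in X) .
\end{equation}
The same lemma gives $\|\one_S\| \leq m_{t+1} \mu(S) + 2^{t+2}/m_{t+1}$ for every $t$. Consequently, for $f \in X$ we have $\|f \one_S\| \to 0$ as $\mu(S) \to 0$. It follows that $X$ is an ideal in $L_1$ with order continuous norm, and that $\alg$-simple functions are dense in $X$. In particular, $X$ is separable.

\subsection{Conditional expectations}

\begin{prop}\label{pap}
As operators on $X$, the $\EE_r$ satisfy $\|\EE_r\| \to 1$, and $\EE_r \to I_X$ point-norm. Part $(2)$ of \Cref{main} holds.
\end{prop}

\begin{proof}
Fix $r$, and let $\gamma_r = \sup_{l > r} 4^l/m_l$. We claim that for every $\varphi \in \KK_l$ there exists $\varphi' \in \KK_l$ with
\begin{equation}\label{almost invariant}
\varphi' \leq \EE_r \varphi \leq \varphi' + 2^{-l} \gamma_r .
\end{equation}
Only the right hand inequality needs proof, as $\varphi'$ can be replaced by $\varphi' \wedge \EE_r \varphi$. If $l > r$, then $\EE_r \varphi \leq 2^r \|\varphi\|_1 \leq 2^{-l} \gamma_r$, and we take $\varphi' = 0$. If $\varphi \in \DD_l$, then $\EE_r \varphi \in \DD_l$.

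Now suppose $l \leq r$, and $\varphi$ is as in \eqref{rule}. Let $e$ be the number of indices $i$ with $l_i \leq r$, so $\varphi_i' = 0$ for $i > e$. The functions $\varphi_1', \ldots, \varphi_e'$, given by the induction hypothesis, form an $l$-admissible chain. Indeed, their supremum norms have not increased. In the special case, the sets $A_1, \ldots, A_{e-1}$ belong to $\Sigma_{l_e} \subset \Sigma_r$, so $\varphi_i'$ vanishes outside $A_i$ for $i < e$. The function $\varphi' = m_l^{-1} \sum_{i \leq e} \varphi_i'$ works, because $\sum_i 2^{-l_i} \leq 2^{-l}$.

By \eqref{almost invariant}, $s_l(\EE_r f) \leq s_l(f) + \gamma_r \|f\|_1$. Hence $1 \leq \|\EE_r\| \leq 1 + 8 \gamma_r \to 1$. Point-norm convergence follows from the density of $\alg$-simple functions, and the operators $\EE_r/\|\EE_r\|$ witness the $1$-PAP.

The partial sum projections of the Haar system have the form $M_{\one_S} \EE_{r+1} + M_{1 - \one_S} \EE_r$, so they are uniformly bounded. For $\Omega = \Nat$, the assertion about unit vectors follows from order continuity.
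\end{proof}

\section{Splitting, and rapidly increasing sequences}\label{s:split}

We show that a vector can be cut into two pieces. One is small on all functionals of large weight. On the other, long chains do not accumulate.

\begin{prop}\label{split}
Suppose $x \in L_\infty$, $x \geq 0$, and $\|x\| \leq 1$. For every even $j$, and every $L \geq j+2$, there exists a measurable set $A$ so that:
\begin{enumerate}
 \item $s_l(x \one_{\Omega \setminus A}) \leq \eta_j$ for every $l > L$.
 \item $\sum_{i=1}^d \int_A x \varphi_i \, d\mu \leq n_j (4 + 3 d \eta_{L-1})$ for every chain $(\varphi_i)_{i=1}^d$.
 \item $\|x \one_A\|_1 \leq 1/b_L$.
\end{enumerate}
\end{prop}

\begin{proof}
Keep $x$ fixed, and use downward induction on $L$. If $L$ is large, then $s_l(x) \leq 2\|x\|_\infty/m_l \leq \eta_L$ for $l > L$, so $A = \emptyset$ works for all even $j \leq L-2$. Now fix $j$ and $L$, and assume the result for all larger values of $L$.

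\emph{Step 1: separating the weights.} For $l > L$, apply the induction hypothesis with $l+2$ in place of $L$, and with the even one of the numbers $l-2, l-1$ in place of $j$. Denote the resulting set by $F_l$. By \eqref{recursion}, together with (2) and (3),
$$
s_l(x \one_{F_l}) \leq \max \Big\{ \frac{b_l}{b_{l+2}} , \ \frac{n_{l-1} (4 + 3 n_l \eta_{l+1})}{m_l} \Big\} \leq \eta_{l-1} .
$$
By (1), $s_k(x \one_{\Omega \setminus F_l}) \leq \eta_{l-2}$ for $k > l+2$. For $\omega \in \Omega$, let $w(\omega)$ be the least $l > L$ with $\omega \notin F_l$, and set $w(\omega) = \infty$ if there is none. We have $\{w > l\} \subset F_l$, and $\{w \leq t\} = \cup_{L < l \leq t} (\Omega \setminus F_l)$. Therefore,
\begin{align}
s_l(x \one_{\{w > l\}}) & \leq \eta_L && (l > L), \label{above} \\
s_k(x \one_{\{w \leq t\}}) & \leq \sum_{l > L} \eta_{l-2} \leq 2 \eta_{L-1} && (k > t+2). \label{below}
\end{align}

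\emph{Step 2: selecting the cuts.} Write $x_t = x \one_{\{x \leq m_t\}}$, and let $t_0 = L$. Given $t_{a-1}$, let $t_a$ be the least $t$ so that
$$
s_l(x_t) > \eta_j/2 \quad \textrm{for some } l > t_{a-1} .
$$
If there is no such $t$, we stop. Otherwise, select $l_a > t_{a-1}$ and $\varphi_a \in \KK_{l_a}$ with $\int x_{t_a} \varphi_a > \eta_j/2$. For $l > \max\{t,L\}$ we have $s_l(x_t) \leq 2 m_{l-1}/m_l \leq \eta_j/2$. Hence
$$
t_{a-1} < l_a \leq t_a .
$$
It follows that the functions $\psi_a = \varphi_a \wedge m_{t_a + 1} \in \KK_{l_a}$ form a chain, with weights exceeding $j$. By \Cref{basic}(1),
$$
\int x \psi_a \, d\mu \geq \frac{\eta_j}2 - m_{t_a} \frac{2^{t_a+2}}{m_{t_a+1}} \geq \frac{\eta_j}4 .
$$
If $t_1, \ldots, t_{n_j}$ were all defined, then, as $j$ is even, we would get $s_j(x) \geq n_j \eta_j/(4 m_j) = m_j/4 > 1$. So the process stops at some $t_N$, with $0 \leq N < n_j$.

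\emph{Step 3: the set $A$.} Define
$$
A = \bigcup_{a=1}^N G_a , \qquad \textrm{where} \quad G_a = \{ w \leq t_a \} \cap \{ x > m_{t_a - 1} \} .
$$
As $A \subset \{x > m_L\}$, (3) follows from \Cref{basic}(2).

To verify (1), fix $l > L$. If $l > t_N$, then $s_l(x) \leq \eta_j/2$ by the stopping rule, since $x_t = x$ for large $t$. Otherwise, $t_{a-1} < l \leq t_a$ for some $a$. Then
$$
\Omega \setminus A \subset \{w > l\} \cup \{x \leq m_{t_a - 1}\} .
$$
By \eqref{above} and the minimality of $t_a$, we obtain $s_l(x \one_{\Omega \setminus A}) \leq \eta_L + \eta_j/2 \leq \eta_j$.

To verify (2), apply \Cref{basic}(3) to $f = x \one_{G_a}$, with $t = t_a - 1$ and $t' = t_a + 2$. By \Cref{basic}(2), $m_t \|f\|_1 \leq m_t/b_t \leq \eta_L$. By \eqref{below}, $\sup_{k > t'} s_k(f) \leq 2 \eta_{L-1}$. Thus a chain of length $d$ contributes at most $4 + 3 d \eta_{L-1}$ on each $G_a$. Summing over $a$ completes the proof.
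\end{proof}

Call $(u_i) \subset \ball(X)$ a \emph{rapidly increasing sequence} (\emph{RIS}) if $\|u_i\|_1 \to 0$, and there is a constant $C \geq 1$ so that
\begin{equation}\label{ris}
\limsup_i s_l(u_i) \leq \frac{C}{m_l} \qquad \textrm{for every } l .
\end{equation}
Subsequences of a RIS are RIS. It is essential for what follows that $C$ is allowed to depend on the sequence.

\begin{cor}\label{ris suffice}
Let $T$ be a bounded operator from $X$ to a Banach space. Suppose $(x_i) \subset \ball(X)$ satisfies $\|x_i\|_1 \to 0$ and $\inf_i \|T x_i\| > 0$. Then there exists a RIS $(u_i)$ with $\inf_i \|T u_i\| > 0$.
\end{cor}

\begin{proof}
Truncating, we can assume that each $x_i$ is a bounded function, and $\|T x_i\| \geq c > 0$. Find $L_i \to \infty$ so that $m_{L_i} \|x_i\|_1 \to 0$. For even $j \leq L_i - 2$, let $A_{ji}$ be the set which \Cref{split} associates with $|x_i|$, $j$, and $L_i$.

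Suppose first that $\limsup_i \|T (x_i \one_{A_{ji}})\| > 0$ for some $j$. By \eqref{recursion} and \Cref{split}(2),
$$
\limsup_i s_l(x_i \one_{A_{ji}}) \leq \limsup_i \frac{n_j (4 + 3 n_l \eta_{L_i - 1})}{m_l} = \frac{4 n_j}{m_l}
$$
for each $l$. So a subsequence of $(x_i \one_{A_{ji}})_i$ has the desired properties.

Otherwise, select $i(2) < i(4) < \ldots$ so that the vectors $v_j = x_{i(j)} \one_{\Omega \setminus A_{j,i(j)}}$ satisfy $\|T v_j\| \geq c/2$. Apply \Cref{basic}(3) with $t = t' = L_{i(j)}$. By \Cref{split}(1), an $l$-admissible chain contributes at most
$$
1 + n_l \big( m_{L_{i(j)}} \|x_{i(j)}\|_1 + \eta_j \big)
$$
on $v_j$. For fixed $l$, this tends to $1$ as $j \to \infty$. By \eqref{recursion}, $(v_j)$ is a RIS.
\end{proof}

\section{Exact vectors}\label{s:exact}

We say that $z \in X$ is \emph{$j$-exact with constant $C$} if
\begin{equation}\label{exact}
\|z\|_1 \leq \frac{C}{m_j} , \qquad s_j(z) \leq C , \qquad s_l(z) \leq \frac{C}{m_{\min\{l,j\}}} \quad (l \neq j) .
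\end{equation}
In this case $\|z\| \leq C$, and every function of smaller modulus is $j$-exact with the same constant.

A statement is said to hold for \emph{sparse} tuples $i_1 < \ldots < i_N$ if it holds whenever $i_1$ is large enough, $i_2$ is large enough depending on $i_1$, and so on. Any two such statements can be satisfied simultaneously.

\subsection{Upper and lower estimates}

\begin{lem}\label{upper}
Suppose $(u_i)$ is either a RIS, or a sequence in $\ball(L_\infty)$ which is weakly null in $L_2$. Then there exists $C$ with the following property. For every $j$, for sparse tuples $i_1 < \ldots < i_{n_j}$, and for all choices of signs,
$$
z = \frac{m_j}{n_j} \sum_{a=1}^{n_j} \pm u_{i_a}
$$
is $j$-exact with constant $C$.
\end{lem}

\begin{proof}
We first obtain, with $C_0$ independent of $j$,
\begin{equation}\label{pre exact}
\|z\|_1 \leq \frac{C_0}{m_j} , \qquad s_j(z) \leq C_0 , \qquad s_l(z) \leq \frac{C_0 m_j}{n_j} \quad (l > j) .
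\end{equation}

In the bounded case, sparse tuples satisfy $|\int u_{i_a} u_{i_b}| \leq 1/n_j$ for $a \neq b$. So $\|z\|_2 \leq 2 m_j/\sqrt{n_j} = 2/m_j$. Also $\|z\|_\infty \leq m_j$, hence $s_l(z) \leq 2 m_j/m_l$. This gives \eqref{pre exact} with $C_0 = 2$.

Now let $(u_i)$ be a RIS, with constant $C_1$ in \eqref{ris}. For sparse tuples, $\|z\|_1 \leq 1/m_j$. Moreover, by \eqref{ris} and \eqref{vanish}, there are $j = k_0 < k_1 < \ldots < k_{n_j}$ so that
$$
s_l(u_{i_a}) \leq \frac{2C_1}{m_l} \quad (l \leq k_{a-1}), \qquad s_l(u_{i_a}) \leq \frac1{n_j} \quad (l > k_a) .
$$
For each $l$, one of these bounds applies to all indices $a$ but at most one. Therefore $s_l(z) \leq 2 C_1 m_j/m_l + 2 m_j/n_j$, and \eqref{pre exact} holds with $C_0 = 4 C_1$.

It remains to show that \eqref{pre exact} implies $s_l(z) \leq 3C_0/m_l$ for $l < j$. We use downward induction on $l$. The first term in \eqref{recursion} is at most $C_0 b_l/m_j \leq C_0/m_l$. The weights of an $l$-admissible chain are distinct and exceed $l$, so such a chain contributes at most
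$$
\sum_{l < k < j} \frac{3C_0}{m_k} + C_0 + n_l \frac{C_0 m_j}{n_j} \leq 3 C_0 .
$$
Thus $C = 3C_0$ works.
\end{proof}

\begin{lem}\label{lower}
Suppose $(y_i) \subset X$ is bounded, and $\inf_i \|y_i\| > 0$. After passing to a subsequence, there exists $c > 0$ with the following property. For every even $j$, and for sparse tuples $i_1 < \ldots < i_{n_j}$, there is a choice of signs so that
$$
s_j \Big( \frac{m_j}{n_j} \sum_{a=1}^{n_j} \pm y_{i_a} \Big) \geq c .
$$
\end{lem}

\begin{proof}
Suppose first that $\|y_i\|_1 \geq 2c > 0$ along a subsequence, and consider any tuple from it. Partition $\Omega$ into sets $S_\vr$, indexed by $\vr \in \{-1,1\}^{n_j}$, so that $\sum_a \vr_a y_{i_a} = \sum_a |y_{i_a}|$ on $S_\vr$. Then
$$
\sum_\vr \int_{S_\vr} \sum_a \vr_a y_{i_a} \, d\mu \geq 2 c n_j = c n_j \sum_\vr \Big( \mu(S_\vr) + \frac1{b_j} \Big) .
$$
For at least one $\vr$, the term on the left is no smaller than the corresponding term on the right. Now test against $m_j^{-1} (\mu(S_\vr) + b_j^{-1})^{-1} \one_{S_\vr}$, which belongs to $\DD_j$.

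Next suppose $\|y_i\|_1 \to 0$. Let
$$
\rho = \limsup_i \|y_i\| > 0, \qquad \theta_t = \limsup_i \sup_{k > t} s_k(y_i), \qquad \theta = \lim_t \theta_t .
$$
We claim that $\theta > 0$. By \eqref{recursion}, and \Cref{basic}(3) with $t' = t$, we have $\limsup_i s_l(y_i) \leq (\rho + n_l \theta_t)/m_l$ for all $l$ and $t$. If $\theta = 0$, then $\limsup_i s_l(y_i) \leq \rho/8$ for every $l$. Hence $\rho \leq \max\{\rho/8, \theta_t\}$ for every $t$, which is impossible.

Passing to a subsequence, we therefore find $l_i \to \infty$ and $\varphi_i \in \KK_{l_i}$ with $\int |y_i| \varphi_i \geq \theta/2$. For even $j$ and sparse tuples, $(\varphi_{i_a})_a$ is a $j$-admissible chain. So $\varphi = m_j^{-1} \sum_a \varphi_{i_a} \in \KK_j$. The average of $|\sum_a \pm y_{i_a}|$ over all signs dominates each $|y_{i_a}|$ pointwise. Hence, for some choice of signs,
$$
\int \Big| \sum_a \pm y_{i_a} \Big| \varphi \, d\mu \geq \frac1{m_j} \sum_a \int |y_{i_a}| \varphi_{i_a} \, d\mu \geq \frac{\theta n_j}{2 m_j} . \qedhere
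$$
\end{proof}

\subsection{Reflexivity, and non-compact operators}

\begin{prop}\label{reflexive}
$X$ is reflexive.
\end{prop}

\begin{proof}
A Banach lattice is reflexive if and only if it contains no disjoint sequence equivalent to the unit vector basis of $c_0$ or of $\ell_1$ (see \cite[Section 2.4]{MN}). Let $(x_i) \subset X$ be normalized and disjoint. As $n_j/m_j \to \infty$, \Cref{lower} shows that $(x_i)$ is not equivalent to the basis of $c_0$.

Suppose it is equivalent to the basis of $\ell_1$. Then some $h \in X^*$ satisfies $h(x_i) = 1$ for all $i$. The measures of the supports of $x_i$ tend to $0$, hence $\|x_i\|_1 \to 0$ by \Cref{basic}(2). \Cref{ris suffice} provides a RIS $(u_i)$ with $|h(u_i)| \geq c > 0$. With suitable signs, \Cref{upper} gives, for every $j$, a vector $z$ with $\|z\| \leq C$ and $h(z) \geq c m_j$. This is impossible.
\end{proof}

\begin{prop}\label{noncompact}
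If $T \in B(X)$ is not compact, then there exist $c, C > 0$ so that, for every even $j$, some $z$ is $j$-exact with constant $C$ and satisfies $s_j(Tz) > c$.
\end{prop}

\begin{proof}
It suffices to find $(u_i)$ as in \Cref{upper}, with $\inf_i \|T u_i\| > 0$. We then combine that lemma with \Cref{lower}, applied to $y_i = T u_i$.

Suppose $T(\ball(L_\infty))$ is not relatively compact in $X$. Find $(f_i) \subset \ball(L_\infty)$, weakly convergent in $L_2$, for which $(T f_i)$ is separated. Then $u_i = (f_{2i} - f_{2i+1})/2$ works.

Now suppose $T(\ball(L_\infty))$ is relatively compact. Then
$$
\inf_t \sup_{x \in \ball(X)} \big\| T \big( x \one_{\{|x| > m_t\}} \big) \big\| > 0 ,
$$
since otherwise $T(\ball(X))$ would be totally bounded. By \Cref{basic}(2), there is a sequence $(x_t) \subset \ball(X)$ with $\|x_t\|_1 \to 0$ and $\inf_t \|T x_t\| > 0$. Apply \Cref{ris suffice}.
\end{proof}

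\section{Operators on $X$}\label{s:operators}

\begin{proof}[Proof of \Cref{main}]
Parts (1) and (2) were established in \Cref{s:lattice} and \Cref{reflexive}. To prove (3), fix $T \in B(X)$.

\emph{Step 1: removing the diagonal.} Let $\Phi_r(T) = \sum_I M_{\one_I} T M_{\one_I}$, where $I$ runs over the atoms of $\Sigma_r$. This is the average of the operators $M_\vr T M_\vr$ over all $\Sigma_r$-measurable $\vr : \Omega \to \{-1,1\}$. Hence $\|\Phi_r(T)\| \leq \|T\|$.

By reflexivity, $(\Phi_r(T))$ has a limit $D$ in the weak operator topology, along a free ultrafilter. This limit commutes with $M_{\one_A}$ for every $A \in \alg$. Let $g = D \one$. Then $D \one_A = g \one_A$ for $A \in \alg$, and, by approximation, for every measurable $A$. Consequently $\|g\|_\infty \leq \|T\|$, and $D = M_g$.

Let $R = T - M_g$. Then $0$ is a weak operator cluster point of the sequence $\Phi_r(R) = \Phi_r(T) - M_g$. Assume that $R$ is not compact; we shall reach a contradiction.

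\emph{Step 2: separating the supports.} Let $c$ and $C$ be given by \Cref{noncompact}, applied to $R$. We claim that for every even $j$ there exist $A \in \alg$, $\varphi \in \KK_j$, and a vector $z$, $j$-exact with constant $C$, so that
\begin{equation}\label{pair}
z = 0 \textrm{ on } A, \qquad \varphi = 0 \textrm{ outside } A, \qquad \int |Rz| \varphi \, d\mu \geq \frac{c}8 .
\end{equation}
Indeed, take a $j$-exact $z'$ and $\varphi' \in \KK_j$ with $\int |Rz'| \varphi' > c$. The bounded function $\psi = \varphi' \, \mathrm{sign}(Rz')$ defines a functional on $X$. Choose $r$ so that $|\int \psi \, \Phi_r(R) z'| < c/2$.

Form a random set $A$ by including each atom of $\Sigma_r$ independently, with probability $1/2$. The expected value of $M_{\one_A} R M_{\one_{\Omega \setminus A}}$ equals $(R - \Phi_r(R))/4$. So, for some $A$,
$$
\int_A \psi \, R(z' \one_{\Omega \setminus A}) \, d\mu \geq \frac{c}8 .
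$$
Then $z = z' \one_{\Omega \setminus A}$ and $\varphi = \varphi' \one_A$ satisfy \eqref{pair}.

\emph{Step 3: a special chain.} Fix an odd $J$. Recursively select even numbers $J < j_1 < \ldots < j_{n_J}$, and triples $(A_a, \varphi_a, z_a)$ satisfying \eqref{pair} with $j = j_a$. Each value of $\sigma$ is attained infinitely often, so we can arrange that
$$
\sigma(j_a) = (A_1, \ldots, A_{a-1}) , \qquad m_{j_a} \geq \|\varphi_{a-1}\|_\infty \quad (a > 1),
$$
and that $\sigma(j_1)$ is empty. Then $(\varphi_a)$ is $J$-admissible, hence $m_J^{-1} \sum_a \varphi_a \in \KK_J$. Let $y = \sum_a |z_a|$. Averaging over signs, as in the proof of \Cref{lower}, we get
\begin{equation}\label{large}
\|R\| \, \|y\| \geq \max_\pm \Big\| \sum_a \pm R z_a \Big\| \geq \frac{c \, n_J}{8 m_J} = \frac{c}8 m_J^3 .
\end{equation}

\emph{Step 4: estimating $\|y\|$.} By \eqref{exact},
\begin{equation}\label{off weight}
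s_l(z_a) \leq \frac{C}{m_{J+1}} \qquad \textrm{whenever } l > J \textrm{ and } l \neq j_a .
\end{equation}
Therefore $s_l(y) \leq C + C n_J/m_{J+1} \leq 2C$ for $l > J$. For $l \leq J$, the first term in \eqref{recursion} satisfies $b_l \|y\|_1 \leq C b_J n_J/m_{J+1} \leq C$.

Consider a $J$-admissible chain $(\psi_e)$, with weights $k_e$ and sets $A_e'$. We estimate
$$
\sum_e \int y \psi_e \, d\mu = \sum_{e,a} \int |z_a| \psi_e \, d\mu .
$$
By \eqref{off weight}, the pairs with $k_e \neq j_a$ contribute at most $C n_J^2/m_{J+1} \leq C$ in total. If $k_e = j_a$, then $e = a$, as we see by comparing the lengths of $\sigma(k_e)$ and $\sigma(j_a)$.

Suppose such pairs exist, and let $a^*$ be the largest $a$ with $k_a = j_a$. Since $\sigma(k_{a^*}) = \sigma(j_{a^*})$, we have $A_a' = A_a$ for $a < a^*$. For these $a$, the function $\psi_a$ vanishes outside $A_a$, while $z_a$ vanishes on $A_a$. So the only pair of equal weights which can contribute is $(a^*,a^*)$, and it contributes at most $C$. By \eqref{recursion}, $s_J(y) \leq 2C$.

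Finally, for $l < J$, \eqref{recursion} gives $s_l(y) \leq \max\{ C , n_l \sup_{k > l} s_k(y) \}$. Descending from $l = J-1$ to $l = 1$, we conclude that
$$
\|y\| \leq 2C \, n_1 n_2 \cdots n_{J-1} \leq 2 C m_J .
$$
For large $J$, this contradicts \eqref{large}. Hence $R$ is compact.
\end{proof}

\begin{cor}\label{consequences}
Let $X$ be the lattice constructed above.
\begin{enumerate}
 \item The regular operators are norm dense in $B(X)$.
 \item The Calkin algebra of $X$ is isomorphic to $\ell_\infty/c_0$ if $\Omega = \Nat$, and isometrically isomorphic to $L_\infty[0,1]$ if $\Omega = [0,1]$.
 \item If $\Omega = [0,1]$, then no infinite dimensional complemented subspace of $X$ has an unconditional basis. In particular, no infinite sequence of non-zero disjoint vectors spans a complemented subspace.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By \Cref{pap}, $M_g + R$ is the norm limit of $M_g + \EE_r R$. Multiplications and finite rank operators are regular.

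(2) For $\Omega = \Nat$, the operator $M_g$ is compact exactly when $g \in c_0$. For $\Omega = [0,1]$, a non-zero $M_g$ is bounded below on an infinite dimensional band, so it is not compact. In that case the function $g = g(T)$ in \Cref{main}(3) is unique. The map $T \mapsto g(T)$ is a contractive algebra homomorphism, whose kernel consists of the compact operators. It has the isometric right inverse $g \mapsto M_g$.

(3) Suppose $P$ is a projection onto a subspace with an unconditional basis $(e_k)_{k \in \Nat}$. For $N \subset \Nat$, let $P_N$ be $P$ followed by the basis projection onto the closed span of $(e_k)_{k \in N}$. Then $g(P_N)$ is the indicator function of a set $S_N$. If $N$ is infinite, then $P_N$ is not compact, so $\mu(S_N) > 0$. If $N \cap N'$ is finite, then $P_N P_{N'}$ has finite rank, so $\mu(S_N \cap S_{N'}) = 0$.

An uncountable almost disjoint family of infinite subsets of $\Nat$ thus produces uncountably many essentially disjoint sets of positive measure, which is impossible. It remains to recall that disjoint sequences of non-zero vectors are unconditional basic sequences.
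\end{proof}

\begin{rem}
For $\Omega = [0,1]$, the inclusions $L_\infty \subset X \subset L_1$ cannot both be improved within the $L_p$ scale. If $L_q \subset X \subset L_p$ with $1 < p \leq q < \infty$, then, by Khintchine's inequality, the Rademacher functions span a complemented copy of $\ell_2$ in $X$. This is incompatible with \Cref{consequences}(3).
\end{rem}

\section{Bases in free Banach lattices}\label{s:free}

In $X$, a basis was provided by conditional expectations. For the lattices $\fbp[E]$, viewed as spaces of functions on $E^*$ (see \cite{OTTT}), interpolation at finitely many points can be used instead.

\begin{thm}\label{free basis}
If a separable Banach space $E$ has the $\lambda$-AP, and $1 \leq p \leq \infty$, then $\fbp[E]$ has a Schauder basis.
\end{thm}

\begin{proof}
Let $Z = \fbp[E]$; this space is separable. For a finite $S \subset E^*$, the functions vanishing on $S$ form a closed ideal $Z_S$ of finite codimension. Denote by $q_S : Z \to Z/Z_S$ the quotient map. We quote two facts.

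(a) For any finite dimensional $F \subset Z$ and $\vr > 0$, there is an operator of the form $Tf = \sum_{i=1}^n f(x_i^*) g_i$ on $Z$, with $\|T\| \leq \lambda + \vr$ and $\|(I - T)|_F\| < \vr$. These are the operators built in the proof of \cite[Theorem 3.4]{Oi}.

(b) Finite dimensional Banach lattices are projective \cite{dPW}. In particular, $q_S$ has a linear right inverse $V_S$ with $\|V_S\| \leq 2$.

Fix a finite dimensional $F \subset Z$, and a finite $S_0 \subset E^*$. Take $T$ as in (a), and let $S = S_0 \cup \{x_1^*, \ldots, x_n^*\}$. Let $\Pi$ be a projection onto $T(F)$, of norm at most $\dim F$. If $\vr$ is small enough, then
$$
T_1 = T + (I - T) (T|_F)^{-1} \Pi T
$$
is the identity on $F$, vanishes on $Z_S$, and has norm at most $2\lambda$. Define
$$
P = T_1 + V_S q_S (I - T_1) .
$$
Then $q_S P = q_S$, and $P$ vanishes on $Z_S$. So $P$ is a projection with kernel $Z_S$. It is the identity on $F$, and $\|P\| \leq \kappa := 6 \lambda + 2$.

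Iterating, we obtain finite sets $S_1 \subset S_2 \subset \ldots$, and projections $P_k$ with $\ker P_k = Z_{S_k}$ and $\|P_k\| \leq \kappa$, whose ranges increase and have dense union. Then $P_k P_{k'} = P_{\min\{k,k'\}}$. Hence the spaces $F_1 = \ran P_1$ and $F_k = \ran P_k \cap Z_{S_{k-1}}$ ($k \geq 2$) form a finite dimensional decomposition of $Z$.

For $f \in \ran P_k$ we have $\|f\|/\kappa \leq \|q_{S_k} f\| \leq \|f\|$. Moreover, $q_{S_k}$ maps $F_k$ onto an ideal of the finite dimensional lattice $Z/Z_{S_k}$, and such an ideal has a $1$-unconditional basis. So the spaces $F_k$ have bases with constants at most $\kappa$. Concatenating them, we obtain a basis of $Z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} G.~Androulakis and Th.~Schlumprecht, \emph{Strictly singular, non-compact operators exist on the space of Gowers and Maurey}, J. London Math. Soc. 64 (2001).

\bibitem{AV} W.~Arendt and J.~Voigt, \emph{Approximation of multipliers by regular operators}, Indag. Math. 2 (1991).

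\bibitem{AD} S.~A.~Argyros and I.~Deliyanni, \emph{Examples of asymptotic $\ell_1$ Banach spaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{AH} S.~A.~Argyros and R.~G.~Haydon, \emph{A hereditarily indecomposable $\mathcal{L}_\infty$-space that solves the scalar-plus-compact problem}, Acta Math. 206 (2011).

\bibitem{AM} S.~A.~Argyros and P.~Motakis, \emph{A reflexive hereditarily indecomposable space with the hereditary invariant subspace property}, Proc. London Math. Soc. 108 (2014).

\bibitem{FHSTT} J.~Flores, F.~L.~Hern\'andez, E.~Spinu, P.~Tradacete, and V.~G.~Troitsky, \emph{Disjointly homogeneous Banach lattices: duality and complementation}, J. Funct. Anal. 266 (2014).

\bibitem{FHT} J.~Flores, F.~L.~Hern\'andez, and P.~Tradacete, \emph{Disjointly homogeneous Banach lattices and applications}, in: Ordered Structures and Applications, Birkh\"auser, 2016.

\bibitem{G} W.~T.~Gowers, \emph{A solution to Banach's hyperplane problem}, Bull. London Math. Soc. 26 (1994).

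\bibitem{GM1} W.~T.~Gowers and B.~Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993).

\bibitem{GM2} W.~T.~Gowers and B.~Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. 307 (1997).

\bibitem{Ko} P.~Koszmider, \emph{Banach spaces of continuous functions with few operators}, Math. Ann. 330 (2004).

\bibitem{LT2} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.

\bibitem{Ma} Y.~Ma, \emph{The approximation property without the bounded approximation property in a separable Banach space and its dual}, arXiv:2611.07930.

\bibitem{MR} B.~Maurey and H.~P.~Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977).

\bibitem{MN} P.~Meyer-Nieberg, \emph{Banach Lattices}, Springer, 1991.

\bibitem{OS} E.~Odell and Th.~Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, in: Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995.

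\bibitem{Oi} T.~Oikhberg, \emph{Geometry of unit balls of free Banach lattices, and its applications}, arXiv preprint, 2023.

\bibitem{OTTT} T.~Oikhberg, M.~A.~Taylor, P.~Tradacete, and V.~G.~Troitsky, \emph{Free Banach lattices}, arXiv:2210.00614.

\bibitem{dPW} B.~de Pagter and A.~W.~Wickstead, \emph{Free and projective Banach lattices}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

\bibitem{Pl} G.~Plebanek, \emph{A construction of a Banach space $C(K)$ with few operators}, Topology Appl. 143 (2004).

\end{thebibliography}

\end{document}
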